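\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newcommand{\ep}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\meas}{\mathrm{meas}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}

\begin{document}

\title{2-Torsion in Class Groups via Quadratic Twists}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the class group of a cubic field $K$ generated by a root of
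$x^3+Ax+B$ has $O(H^{0.2276})$ elements of order 2, where
$H=\max(|A|^3,B^2)$. For pure cubic fields with square-free radicand this
is $O(|\Delta_K|^{0.2276})$, less than the square root of the trivial
bound. We deduce new estimates for the 2-Selmer group, the rank and the
number of integral points of every elliptic curve over $\Q$, in terms of
its height. The proof is unconditional. Its main step shows that a large
2-class group forces most small quadratic twists to have much lower rank
than a 2-descent would allow.
\end{abstract}

\section{Introduction}

For a number field $K$ of degree $n$ and discriminant $\Delta_K$, and a
prime $\ell$, let $h_\ell(K)$ be the number of elements of the class group
$\Cl(K)$ that are killed by $\ell$. Landau \cite{Landau} showed that the
class number and regulator satisfy
\begin{equation}\label{Lan}
h(K)R(K)\ll_n|\Delta_K|^{1/2}(\log|\Delta_K|)^{n-1},
\end{equation}
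and this gives the trivial bound
$h_\ell(K)\ll_{n,\ep}|\Delta_K|^{1/2+\ep}$. The expected truth is that
\begin{equation}\label{conj}
h_\ell(K)\ll_{n,\ell,\ep}|\Delta_K|^{\ep}.
\end{equation}

Ellenberg and Venkatesh \cite{EV} deduced from the Generalized Riemann
Hypothesis (GRH) that
\begin{equation}\label{EVB}
h_\ell(K)\ll_{n,\ell,\ep}|\Delta_K|^{1/2-1/(2\ell(n-1))+\ep}.
\end{equation}
Heath-Brown \cite{HB} showed that much weaker hypotheses suffice for
quadratic and cubic fields, and that none is needed for pure cubic fields.
Widmer \cite{Widmer} has since refined the latter result. As Frei, Sofos
and Widmer \cite{FSW} point out, the zero-free half-plane of \cite{QRH},
combined with \cite[Theorem 5]{HB}, now makes (\ref{EVB}) unconditional
for all cubic fields. For $\ell=2$ the resulting exponent is $3/8$.

For small $\ell$ other methods do better. Chan and Koymans \cite{CK}
obtain the exponent $0.3193\ldots$ for 3-torsion in quadratic fields.
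Bhargava, Shankar, Taniguchi, Thorne, Tsimerman and Zhao \cite{BSTTTZ}
prove that
\begin{equation}\label{six}
h_2(K)\ll_\ep|\Delta_K|^{1/(6-6\beta)+\ep},\qquad
\frac{1}{6-6\beta}=0.2784\ldots,
\end{equation}
for cubic and quartic fields. Here
\[\beta=\frac{1+s}{2s}\log_2\frac{1+s}{2s}
-\frac{1-s}{2s}\log_2\frac{1-s}{2s}=0.4014\ldots\qquad(s=\sqrt3/2)\]
is the Kabatiansky--Levenshtein exponent for kissing numbers. Shankar and
Tsimerman \cite{ST} reach the exponent $1/4$ for certain small $\ell$,
under hypotheses that include GRH and the refined Birch--Swinnerton-Dyer
conjecture.

We shall pass below $1/4$ unconditionally for a large class of cubic
fields. Throughout the paper we write
\[\kappa=\frac{1}{6-4\beta}=0.22756\ldots.\]

\begin{theorem}\label{Pure}
If $K=\Q(\sqrt[3]{d})$ with $d>1$ square-free, then
\[h_2(K)\ll_\ep|\Delta_K|^{\kappa+\ep}\]
for any $\ep>0$.
\end{theorem}

Such a field has $|\Delta_K|\ge 3d^2$, so this is a special case of our
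main result.

\begin{theorem}\label{Main}
Let $K$ be a cubic field generated by a root of $x^3+Ax+B$, where
$A,B\in\Z$, and put $H=\max(|A|^3,B^2)$. Then
\[h_2(K)\ll_\ep H^{\kappa+\ep}\]
for any $\ep>0$.
\end{theorem}

One always has $|\Delta_K|\le 31H$. The theorem improves on (\ref{six})
when $|\Delta_K|\ge H^{0.82}$, and gives an exponent below $1/4$ when
$|\Delta_K|\ge H^{0.92}$. It falls well short of (\ref{conj}). It
concerns only $\ell=2$, and it gives nothing new for cubic fields which
have no generator small enough to satisfy the first of these inequalities.

We will use the following estimate of Helfgott and Venkatesh
\cite[Corollary 3.11]{HV}, in the form stated in
\cite[Section 5.1]{BSTTTZ}. An integral Weierstrass equation, with
discriminant $\Delta_E\neq 0$ and rank $r$ over $\Q$, has
\begin{equation}\label{HVB}
O_\ep\left(|\Delta_E|^\ep\, 2^{(\beta+\ep)r}\right)
\end{equation}
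integral points. It enters both the proof of Theorem \ref{Main} and the
next result.

\begin{corollary}\label{Ell}
Let $E$ be any elliptic curve $y^2=x^3+Ax+B$ with $A,B\in\Z$, and put
$H=\max(|A|^3,B^2)$. Then
\[\#\mathrm{Sel}_2(E)\ll H^{0.2276},\qquad
\mathrm{rank}\,E(\Q)\le 0.3284\log H+O(1),\]
and $E$ has $O(H^{0.0914})$ integral points.
\end{corollary}

Indeed Brumer and Kramer \cite[Proposition 7.1]{BK} show that
$\#\mathrm{Sel}_2(E)\ll_\ep H^\ep h_2(K)$, where $K$ is the algebra
$\Q[x]/(x^3+Ax+B)$; see also \cite[Section 5.1]{BSTTTZ}. If $K$ is not a
field then genus theory gives $h_2(K)\ll_\ep H^\ep$, and otherwise Theorem
\ref{Main} applies. This proves the first two assertions, and the third
follows from (\ref{HVB}). The corresponding constants in
\cite[Theorem 1.2]{BSTTTZ}, with $|\Delta_E|$ in place of $H$, are
$0.2784\ldots$, about $0.4017$, and $0.1117\ldots$.
\bigskip

The proof of (\ref{six}) is a feedback argument, and we adopt the same
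plan. Classes of order 2 produce integral points on a family of elliptic
curves, these points are counted by (\ref{HVB}), and the ranks are bounded
in terms of $h_2(K)$ again. In the setting of Theorem \ref{Main} we can
take the family to consist of the quadratic twists
\[E_a:\; y^2=x^3+Aa^2x+Ba^3\]
with $a\ll H^{1/6}$. Write $r(a)$ for the rank of $E_a(\Q)$. A 2-descent
bounds $2^{r(a)}$ by roughly $h_2(K)$. It can do no better, because all
these twists have 2-Selmer groups of roughly that size. Our new input is
that the ranks are nonetheless much smaller on average, even when the
range for $a$ is short.

\begin{theorem}\label{Twist}
Let $K$ and $H$ be as in Theorem \ref{Main}. For any positive integer $k$,
any $T\ge 1$ and any $\ep>0$ we have
\[\sum_{0<|a|\le T}2^{r(a)}\ll_{k,\ep}
(HT)^\ep\, h_2(K)^{1-1/k}\left(T+|\Delta_K|^{1/(2k)}\right).\]
\end{theorem}

We shall take $k=3$. This replaces $h_2(K)$ by $h_2(K)^{2/3}$ in the
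feedback, and so turns $6-6\beta$ into $6-4\beta$.

To prove Theorem \ref{Twist} we fix a Selmer class, and ask for how many
$a$ it can come from a rational point of $E_a$. The class determines a
quartic field $L$ with $|\Delta_L|=|\Delta_K|$, whose class group has
essentially as much 2-torsion as that of $K$. Each admissible $a$ is
essentially the norm of an ideal in one fixed coset of $\Cl(L)^2$. This is
the classical second descent, as in Merriman, Siksek and Smart \cite{MSS}.
The variation of the second descent under twisting was studied by Smith
\cite{Smith} for fixed curves, but here the twists are small compared with
the curve. We multiply $k$ of the ideals together to reach norms of size
$|\Delta_L|^{1/2}$, and apply the following estimate. By a \emph{first
degree} prime of $L$ we mean a prime ideal $\fp$ with $L_\fp=\Q_p$.

\begin{theorem}\label{Ideals}
Let $L$ be a quartic field, let $X\ge|\Delta_L|$ and $\eta\in(0,1)$, and
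put $P=X^\eta$. Suppose that $L$ has at least $P/(10\log P)$ first degree
primes with norm in $(P,2P]$. Let $C$ be a subgroup of $\Cl(L)$ containing
all squares. Then for any $Z\ge 1$, each coset of $C$ contains
\[O_\eta\left(P^7\,\frac{Z+|\Delta_L|^{1/2}}{[\Cl(L):C]}\right)\]
integral ideals of norm at most $Z$.
\end{theorem}

The hypothesis on primes turns out to hold for a positive proportion of
the relevant fields $L$, for an elementary reason. Thus we need no
information about zeros of their zeta-functions.

\section{Counting Ideals --- Proof of Theorem \ref{Ideals}}

We work with the Arakelov class group, for which see Schoof \cite{Schoof}.
Its use in torsion problems goes back to \cite{EV}. Write $D=|\Delta_L|$,
and let $\cP$ be the set of primes in the statement of the theorem. In
this section implied constants may depend on $\eta$. We may suppose that
$X$ is large in terms of $\eta$, since otherwise there are only $O(1)$
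fields $L$ to consider.

Let $L_\R=L\otimes\R$, and let $\|z\|$ be the largest modulus of the real
and complex components of $z\in L_\R$. We use the measure on $L_\R$ that
is self-dual for the pairing $\Tr(zw)$. An \emph{ideal lattice} is a set
$\Lambda=u\fb$, with $u\in L_\R^\times$ and $\fb$ a fractional ideal of
$L$. These form a group under multiplication. The ideal class of $\fb$
depends only on $\Lambda$, and we call it the class of $\Lambda$. The
covolume of $\Lambda$ is
\[V(\Lambda)=|N(u)|N(\fb)D^{1/2}.\]
The dual lattice is $\Lambda^*=\mathfrak{d}^{-1}\Lambda^{-1}$, where
$\mathfrak{d}$ is the different, and $V(\Lambda^*)=V(\Lambda)^{-1}$.

Let $\mu(\Lambda)$ be the least value of $\|z\|$ for non-zero
$z\in\Lambda$. Minkowski's theorem gives
$\mu(\Lambda)\le V(\Lambda)^{1/4}$. For non-zero $z\in\Lambda$ the ideal
$z\Lambda^{-1}$ is integral, and
\begin{equation}\label{normz}
1\le N(z\Lambda^{-1})\le\|z\|^4D^{1/2}/V(\Lambda).
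\end{equation}
For a shortest vector the right-hand side is at most $D^{1/2}\le X$.
Hence
\begin{equation}\label{few}
\#\{\fp\in\cP:\fp\mid z\Lambda^{-1}\}\le 1/\eta
\quad\mbox{if }\|z\|=\mu(\Lambda).
\end{equation}

Fix a Haar measure on $U=\{u\in L_\R:|N(u)|=1\}$, depending only on the
signature of $L$. The ideal lattices of covolume $D^{1/2}$ form a compact
group, which is an extension of $\Cl(L)$ by $U/\cO_L^\times$ and so
inherits a Haar measure. We transfer this measure to the coset consisting
of lattices of covolume 1. For a coset $\cC$ of $C$ let $\Omega(\cC)$ be
the set of lattices of covolume 1 whose class lies in $\cC$. By
(\ref{Lan}),
\begin{equation}\label{vol}
\meas\,\Omega(\cC)\ll\frac{h(L)R(L)}{[\Cl(L):C]}
\ll\frac{D^{1/2}(\log X)^3}{[\Cl(L):C]}.
\end{equation}
On $\Omega(\cC)$ we have $D^{-1/8}\le\mu(\Lambda)\le 1$, by (\ref{normz})
and Minkowski's bound.

We first show that few of these lattices have a short vector. The
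argument is in the spirit of the non-divergence estimates of Eskin,
Margulis and Mozes \cite{EMM}, with the averaging done over squares of
prime ideals.

\begin{lemma}\label{Cusp}
For every coset $\cC$, and $D^{-1/8}\le\rho\le 1$, we have
\[\meas\{\Lambda\in\Omega(\cC):\mu(\Lambda)\le\rho\}
\ll\rho^2P^6\,\meas\,\Omega(\cC).\]
\end{lemma}

\begin{proof}
Let $m$ be the largest integer with $(2P)^{m+4}\le\rho^{-2}$. The lemma
is trivial unless $m\ge 1$. Since $\rho^{-2}\le X$ we have $m\ll 1$.

Suppose $\Lambda_0\in\Omega(\cC)$ has $\mu(\Lambda_0)\le\rho$. We choose
$\fp_1,\ldots,\fp_m\in\cP$ in turn, and put
$\Lambda_j=\fp_j^{-2}\Lambda_{j-1}$. At the $j$-th step let $w$ be a
shortest non-zero vector of $\Lambda_{j-1}^*$, so that
\[\|w\|\le V(\Lambda_{j-1})^{-1/4}\le(2P)^{(m-1)/2}.\]
We allow any $\fp_j\in\cP$ for which $w\notin\fp_j\Lambda_{j-1}^*$. By
(\ref{few}) this excludes at most $1/\eta$ primes. Put $p=N(\fp_j)$. Then
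\[\Lambda_{j-1}^*/\Lambda_j^*=\Lambda_{j-1}^*/\fp_j^2\Lambda_{j-1}^*
\cong\cO_L/\fp_j^2\cong\Z/p^2\Z,\]
and $w$ generates this group. Thus $\Lambda_{j-1}^*=\Z w+\Lambda_j^*$ and
$p^2w\in\Lambda_j^*$. It follows that if
$z\in\Lambda_j\setminus\Lambda_{j-1}$ then $\Tr(zw)$ lies in $p^{-2}\Z$
but not in $\Z$. Since $|\Tr(zw)|\le 4\|z\|\,\|w\|$, any such $z$ has
\[\|z\|\ge\tfrac14(2P)^{-(m+3)/2}>(2P)^{-(m+4)/2}\ge\rho,\]
as $P$ is large. Consequently every shortest vector of $\Lambda_m$ lies
in $\Lambda_0=\fq^2\Lambda_m$, where $\fq=\fp_1\cdots\fp_m$. The number
of sequences that we have allowed is at least
\[(\#\cP-1/\eta)^m\gg(P/\log P)^m\gg\rho^{-2}P^{-6}.\]

For any sequence in $\cP^m$, with product $\fq$, let $W(\fq)$ be the set
of $\Lambda\in\Omega(\cC)$ all of whose shortest vectors lie in
$\fq\Lambda$. The map $\tau_\fq(\Lambda)=N(\fq)^{1/2}\fq^{-2}\Lambda$ is
a measure-preserving bijection of $\Omega(\cC)$, because $C$ contains all
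squares. We have shown that if $\mu(\Lambda_0)\le\rho$ then
$\tau_\fq(\Lambda_0)\in W(\fq)$ for $\gg\rho^{-2}P^{-6}$ sequences. Hence
\[\rho^{-2}P^{-6}\,\meas\{\Lambda\in\Omega(\cC):\mu(\Lambda)\le\rho\}
\ll\sum_{(\fp_1,\ldots,\fp_m)\in\cP^m}\meas\,W(\fq).\]
By (\ref{few}) a given lattice belongs to $W(\fq)$ for at most
$\eta^{-m}\ll 1$ sequences, so the sum is $O(\meas\,\Omega(\cC))$.
\end{proof}

Summing over dyadic values of $\rho$, and using (\ref{vol}), we obtain
\begin{equation}\label{int}
\int_{\Omega(\cC)}\left(\mu(\Lambda)^{-2}+\mu(\Lambda^*)^{-2}\right)
d\Lambda\ll\frac{P^7D^{1/2}}{[\Cl(L):C]}.
\end{equation}
For the second term we have used the fact that $\Lambda\mapsto\Lambda^*$
is a measure-preserving map from $\Omega(\cC)$ onto some $\Omega(\cC')$.

Now put $Y=2(1+ZD^{-1/2})^{1/4}$, and let $\nu(\Lambda)$ count the
non-zero $z\in\Lambda$ with $\|z\|\le Y$. If $\Lambda$ has covolume 1 and
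successive minima $\mu_1\le\cdots\le\mu_4$, then
\[\nu(\Lambda)\ll\prod_{i=1}^4(1+Y/\mu_i)\ll Y^4\prod_{\mu_i<1}\mu_i^{-1}.\]
If at most two of the minima are less than 1, the final product is at
most $\mu(\Lambda)^{-2}$. Otherwise it is $O(\max(1,\mu_4))$, by
Minkowski's second theorem, and this is $O(\mu(\Lambda^*)^{-1})$ by
Mahler's inequality $\mu_4\,\mu(\Lambda^*)\ll 1$. In either case
\begin{equation}\label{nu}
\nu(\Lambda)\ll Y^4\left(\mu(\Lambda)^{-2}+\mu(\Lambda^*)^{-2}\right).
\end{equation}

Pairs $(\Lambda,z)$ with $\Lambda\in\Omega(\cC)$ and $0\neq z\in\Lambda$
correspond bijectively to pairs $(\fa,u)$, with $\fa$ an integral ideal
in $\cC^{-1}=\cC$ and $u\in U$, by means of
\[z=(N(\fa)D^{-1/2})^{1/4}u,\qquad\Lambda=z\fa^{-1}.\]
For fixed $\fa$ the map $u\mapsto\Lambda$ preserves measure locally, whence
\[\int_{\Omega(\cC)}\nu(\Lambda)\,d\Lambda=\sum_{\fa\in\cC}
\meas\{u\in U:\|u\|\le Y(D^{1/2}/N(\fa))^{1/4}\}.\]
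Each $\fa$ with $N(\fa)\le Z$ contributes at least
$\meas\{u\in U:\|u\|\le 2\}\gg 1$. Theorem \ref{Ideals} therefore follows
from (\ref{int}) and (\ref{nu}).

\section{Quadratic Twists --- Proof of Theorem \ref{Twist}}

Let $K=\Q(\theta)$ with $\theta^3+A\theta+B=0$. Put $\Delta=-4A^3-27B^2$,
and let $S$ be the set of primes dividing $2\Delta$. We define $G$ to be
the subgroup of $K^\times/K^{\times 2}$ consisting of those classes which
have even valuation at every prime ideal, and which become squares in
$K\otimes\R$ and in $K\otimes\Q_p$ for each $p\in S$. The norm of any
representative of a class in $G$ is a rational square.

The classes with even valuation everywhere form an extension of
$\Cl(K)[2]$ by $\cO_K^\times/\cO_K^{\times 2}$. Each local condition cuts
out a subgroup of bounded index, so that
\begin{equation}\label{Gsize}
H^{-\ep}h_2(K)\ll_\ep\#G\ll h_2(K).
\end{equation}

We recall from \cite[Section 15]{Cassels} that $(x,y)\mapsto x-a\theta$
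induces an injective homomorphism
\[\delta_a:E_a(\Q)/2E_a(\Q)\to K^\times/K^{\times 2},\]
whose image has even valuation at all primes not dividing $2a\Delta$. Let
$G_a$ consist of those classes in the image which are squares in
$K\otimes\R$ and in $K\otimes\Q_p$ for every $p\mid 2a\Delta$. Then $G_a$
is a subgroup of $G$, and
\begin{equation}\label{Gasize}
2^{r(a)}\ll_\ep(H|a|)^\ep\,\#G_a.
\end{equation}

Our first task is to attach a binary quartic form to each element of $G$.
These are the quartics of Birch and Swinnerton-Dyer \cite{BSD}. We
construct them by the lattice method used by Bhargava and Gross \cite{BG}.
Put
\[g_0(u,v)=4v(u^3+Auv^2+Bv^3).\]

\begin{lemma}\label{Form}
Let $\alpha$ represent a class $t\in G$. Then there are a binary quadratic
form $\xi$ with coefficients in $K$, and binary quartic forms $f$ and $g$
with coefficients in $\Z$, such that
\begin{equation}\label{fg}
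\alpha\,\xi(u,v)^2=f(u,v)-g(u,v)\theta,
\end{equation}
and with the following properties.
\begin{enumerate}
\item[(i)] For any field $F\supseteq\Q$, the map $\xi$ is a bijection from
$\mathbb{P}^1(F)$ to the set of non-zero $\zeta\in K\otimes F$ with
$\alpha\zeta^2\in F+F\theta$, taken modulo $F^\times$.
\item[(ii)] We have $g=g_0\circ\gamma$ for a real matrix $\gamma$ of
determinant $\pm 1$. In particular $g$ has discriminant $4^6\Delta$.
\item[(iii)] If $t\neq 1$ then $g$ has no zero in $\mathbb{P}^1(\Q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $c(z)$ denote the coefficient of $\theta^2$ when $z$ is written in the
basis $1,\theta,\theta^2$. On $\cO=\Z[\theta]$ the bilinear form $c(zz')$
has matrix
\[\begin{pmatrix}0&0&1\\0&1&0\\1&0&-A\end{pmatrix},\]
and so is odd and unimodular, of signature $(2,1)$. If
$z=x_1-2\theta x_2-(2\theta^2+A)x_3$ then $c(z^2)=4(x_2^2-x_1x_3)$. The
conic $c(z^2)=0$ is therefore parametrized by
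\[\xi_0(u,v)=u^2-2\theta uv-(2\theta^2+A)v^2,\]
and one computes that
\begin{equation}\label{dup}
\xi_0(u,v)^2=(u^4-2Au^2v^2-8Buv^3+A^2v^4)-g_0(u,v)\theta.
\end{equation}

For each prime $p$ we may write $\alpha=e_pb_p^2$, with
$b_p\in(K\otimes\Q_p)^\times$ and $e_p$ a unit of $\cO_p=\cO\otimes\Z_p$.
For $p\in S$ we can take $e_p=1$. For other $p$ we use the facts that
$\cO_p$ is the maximal order and that $\alpha$ has even valuations. We
take $b_p=1$ for almost all $p$, and let $I\subset K$ be the lattice whose
completions are $b_p^{-1}\cO_p$. Then $\alpha I^2=\cO$, and the form
$c(\alpha zz')$ on $I$ is integral, unimodular and odd. Since
$\alpha=b_\infty^2$ in $K\otimes\R$, its signature is $(2,1)$. An odd
indefinite unimodular lattice is determined by its signature
\cite[Chapter V, Theorem 4]{Serre}. Hence there is a $\Z$-linear bijection
$\iota:\cO\to I$ with $c(\alpha\,\iota(z)^2)=c(z^2)$. We put
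$\xi=\iota\circ\xi_0$, and (\ref{fg}) and (i) follow.

The map $z\mapsto b_\infty\iota(z)$ is a real automorphism of the form
$x_2^2-x_1x_3$. Up to sign, any such automorphism is the symmetric square
of a real matrix $\gamma$ of determinant $\pm 1$. Thus
$b_\infty\xi=\pm\,\xi_0\circ\gamma$, and on squaring and using (\ref{dup})
we obtain (ii).

Finally, if $g$ has a rational zero then (\ref{fg}) shows that $t$ is
represented by a rational number $q$. Its norm $q^3$ is a square, whence
$q$ is a square and $t=1$.
\end{proof}

The link between the 2-class groups of cubic and quartic fields goes back
to Heilbronn \cite{Heilbronn}. The last assertion of the next lemma is a
version of Tsimerman \cite[Lemma 6.1]{Tsim}, and we include a proof.

\begin{lemma}\label{Quartic}
Let $t\in G$ with $t\neq 1$. Then the form $g$ is irreducible. Let $L$ be
the quartic field that it defines. If $t$ is a square in $K\otimes\Q_p$
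then
\begin{equation}\label{local}
L\otimes\Q_p\cong\Q_p\times(K\otimes\Q_p).
\end{equation}
Moreover $|\Delta_L|=|\Delta_K|$ and $h_2(L)\gg\#G$.
\end{lemma}

\begin{proof}
Write $\Gamma$ for the absolute Galois group of $\Q$, and $\Gamma_p$ for a
decomposition group at $p$. Let $\Sigma$ be the set of four pairs
$\pm\zeta$ in $K\otimes\overline{\Q}=\overline{\Q}^3$ with
$\alpha\zeta^2=1$. Lemma \ref{Form}(i) identifies $\Sigma$, as a
$\Gamma$-set, with the zeros of $g$. It is a torsor under
$M=\{\pm 1\}^3/\{\pm 1\}\cong\F_2^2$, and $\Gamma$ permutes the three
non-zero elements of $M$ as it permutes the conjugates of $\theta$. An
element of $\Gamma$ which acts on $M$ with order 3 acts on $\Sigma$ as a
3-cycle. Since $\Gamma$ has no fixed point, by Lemma \ref{Form}(iii), it
must act transitively. Hence $g$ is irreducible.

If $t$ is a square in $K\otimes\Q_p$ then $\Gamma_p$ fixes a point of
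$\Sigma$, so that $\Sigma\cong M$ as $\Gamma_p$-sets. This gives
(\ref{local}). In particular (\ref{local}) holds for $p\in S$. Both $K$
and $L$ are unramified outside $S$, and so $|\Delta_L|=|\Delta_K|$.

For the final claim we begin with the Kummer map
\[K^\times/K^{\times 2}=H^1(\Gamma,\{\pm 1\}^3)\to H^1(\Gamma,M).\]
It sends each $t'\in G$ to the class of the corresponding torsor, and is
therefore injective on $G$. The image of $t'$ is locally trivial at
infinity and at the primes of $S$, and is unramified elsewhere.

Let $M'$ be the module of affine functions $\Sigma\to\F_2$. Since $M$ is
isomorphic to its dual, by the determinant pairing, there is an exact
sequence
\[0\to\F_2\to M'\to M\to 0.\]
At each place, $t'$ has an unramified lift to the local cohomology of
$M'$. At infinity and on $S$ we take the zero class. At any other prime
$M'$ is unramified, and we use the vanishing of $H^2(\widehat{\Z},\F_2)$.
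The obstruction to a global lift lies in
$H^2(\Gamma,\F_2)=\mathrm{Br}(\Q)[2]$, and vanishes because it vanishes
everywhere locally.

At each prime $p$, a global lift differs from our local lift by a
character $\chi_p\in H^1(\Gamma_p,\F_2)$, and almost all the $\chi_p$ are
unramified. By class field theory for $\Q$ there is a character in
$H^1(\Gamma,\F_2)$ which agrees with $\chi_p$ on inertia for every $p$.
Subtracting it, we obtain a lift of $t'$ which is unramified at every
prime. Thus $H^1(\Gamma,M')$ contains at least $\#G$ classes unramified at
every prime.

The module $M'$ has index 2 in the module $\F_2^\Sigma$ of all functions
on $\Sigma$. Hence the map $H^1(\Gamma,M')\to H^1(\Gamma,\F_2^\Sigma)$ has
kernel of order at most 2. By Shapiro's lemma the target is $H^1(L,\F_2)$.
So $L$ has at least $\#G/2$ characters of order dividing 2 which are
unramified at all finite primes. These are characters of the narrow class
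group, whose map onto $\Cl(L)$ has kernel of order at most 16. It follows
that $h_2(L)\ge\#G/32$.
\end{proof}

We now perform the second descent. For a non-zero integer $a$, let
$a^\flat$ be its largest positive divisor coprime to $2\Delta$.

\begin{lemma}\label{Coset}
Let $t$ and $L$ be as in Lemma \ref{Quartic}. Let $C$ be the subgroup of
$\Cl(L)$ generated by the squares and by the primes above $S$. Then there
is a coset $\cC$ of $C$ which contains an integral ideal of norm
$a^\flat$ for every $a$ such that $t\in G_a$.
\end{lemma}

\begin{proof}
Let $\phi\in L$ be a root of $g(x,1)$, and let $\fc$ be the fractional
ideal $(1,\phi)$. We take $\cC$ to be the coset containing $\fc^{-1}$.

If $t\in G_a$ then $x-a\theta=\alpha\zeta^2$ for some $x\in\Q$ and
$\zeta\in K^\times$. By Lemma \ref{Form}(i) we have $\zeta=q\,\xi(u,v)$
with $q\in\Q^\times$ and coprime integers $u,v$, so that
\begin{equation}\label{ag}
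a=q^2g(u,v).
\end{equation}
The ideal $\fb=(u-v\phi)\fc^{-1}$ is integral and lies in $\cC$.

Let $p\notin S$, so that $p$ does not divide the discriminant of $g$. Over
the integers of an unramified extension of $\Q_p$, the form $g$ is a unit
times a product of four primitive linear forms $l_1,\ldots,l_4$, no two of
which are proportional modulo $p$. The valuations of $\fb$ under the four
embeddings of $L$ are those of the numbers $l_i(u,v)$. Since $u$ and $v$
are coprime, at most one of these valuations is positive. Hence the part
of $\fb$ above $p$ is trivial if $p\nmid g(u,v)$, and is otherwise
$\fp^{\,\mathrm{ord}_p(g(u,v))}$ for a first degree prime $\fp=\fp(p)$.

If $p\mid a^\flat$ but $p\nmid g(u,v)$, we let $\fp(p)$ be any first
degree prime above $p$. There is one by (\ref{local}) and the definition
of $G_a$. The ideal
\[\fa=\prod_{p\mid a^\flat}\fp(p)^{\mathrm{ord}_p(a)}\]
then has norm $a^\flat$. By (\ref{ag}) it differs from $\fb$ only by
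squares and by primes above $S$, and so it lies in $\cC$.
\end{proof}

We are ready to prove Theorem \ref{Twist}. Let $\eta>0$ be small, and
allow implied constants to depend on $k$ and $\eta$. Put $X=32HT$, so that
$X\ge|\Delta_K|$, and let $P=X^\eta$. We may assume that $X$ is large, in
which case $(P,2P]$ contains at least $\frac45P/\log P$ primes. Call
$t\in G$ \emph{good} if it is a square in $K\otimes\Q_p$ for at least one
eighth of these primes.

For any prime $p$, the elements of $G$ which are squares in $K\otimes\Q_p$
form a subgroup of index at most 4. This is clear for $p\in S$. For other
$p$ the image of $G$ consists of classes of units with square norm, and
there are at most 4 of these. Thus on average over $t\in G_a$, the class
$t$ is a square at one quarter or more of the primes in $(P,2P]$. If a
proportion $\sigma$ of $G_a$ is good, we deduce that
$\sigma+(1-\sigma)/8\ge 1/4$, so that $\sigma\ge 1/7$. Writing
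\[n(t)=\#\{a:0<|a|\le T,\;t\in G_a\},\]
we conclude from (\ref{Gasize}) that
\begin{equation}\label{swap}
\sum_{0<|a|\le T}2^{r(a)}\ll X^\eta\sum_{t\;\mathrm{good}}n(t).
\end{equation}

Trivially $n(1)\le 2T$. Suppose that $t\neq 1$ is good, and take $L$, $C$
and $\cC$ as in Lemma \ref{Coset}. By Lemma \ref{Quartic} the field $L$
satisfies the hypotheses of Theorem \ref{Ideals}. Using (\ref{Gsize}) we
also have
\[[\Cl(L):C]\ge 2^{-4\#S}h_2(L)\gg X^{-\eta}h_2(K).\]
If $a_1,\ldots,a_k$ are all counted by $n(t)$, then
$a_1^\flat\cdots a_k^\flat\le T^k$ is the norm of an integral ideal in the
coset $\cC^k$. Each integer arises in this way from $O(X^\eta)$ tuples.
This follows from the divisor bound, since the number of positive integers
up to $T$ composed of primes in $S$ is at most
\[T^\ep\prod_{p\in S}(1-p^{-\ep})^{-1}\ll_\ep(HT)^\ep\]
for any $\ep>0$. Theorem \ref{Ideals} now yields
\[n(t)^k\ll X^{9\eta}\,\frac{T^k+|\Delta_K|^{1/2}}{h_2(K)}.\]
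There are $O(h_2(K))$ classes $t$, so (\ref{swap}) becomes
\[\sum_{0<|a|\le T}2^{r(a)}\ll
X^{10\eta}\,h_2(K)^{1-1/k}\left(T+|\Delta_K|^{1/(2k)}\right).\]
Theorem \ref{Twist} follows on taking $\eta\le\ep/10$.

\section{Proof of Theorem \ref{Main}}

Put $\lambda=H^{1/6}$, so that $|A|\le\lambda^2$ and $|B|\le\lambda^3$,
and let $T=12\lambda$.

\begin{lemma}\label{Small}
Every $t\in G$ with $t\neq 1$ is the image under $\delta_a$ of an integral
point of $E_a$, for some integer $a$ with $0<|a|\le T$.
\end{lemma}

\begin{proof}
We use the notation of Lemma \ref{Form}. The rectangle
$|u|\le\lambda^{1/2}$, $|v|\le\lambda^{-1/2}$ has area 4, and
$|g_0(u,v)|\le 12\lambda$ throughout it. By Minkowski's theorem there is a
non-zero $\mathbf{w}\in\Z^2$ for which $\gamma\mathbf{w}$ lies in the
rectangle. Put $a=g(\mathbf{w})$ and $x=f(\mathbf{w})$. Then $0<|a|\le T$,
by parts (ii) and (iii) of Lemma \ref{Form}. Moreover $x-a\theta$
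represents $t$, by (\ref{fg}). Its norm $x^3+Aa^2x+Ba^3$ is an integer and
a rational square, and so equals $y^2$ for some $y\in\Z$.
\end{proof}

Let $\ep>0$ be small. For $0<|a|\le T$ the discriminant of $E_a$ is
$16a^6\Delta\ll H^2$. Hence (\ref{Gsize}), Lemma \ref{Small} and
(\ref{HVB}) show that
\[h_2(K)\ll_\ep H^\ep\sum_{0<|a|\le T}2^{(\beta+\ep)r(a)}
\ll_\ep H^\ep\,T^{1-\beta-\ep}
\Bigg(\sum_{0<|a|\le T}2^{r(a)}\Bigg)^{\beta+\ep},\]
by H\"older's inequality. Since $|\Delta_K|^{1/6}\ll T$, Theorem
\ref{Twist} with $k=3$ bounds the last sum by
$O_\ep(H^\ep\,T\,h_2(K)^{2/3})$. We therefore have
\[h_2(K)\ll_\ep H^{1/6+2\ep}\,h_2(K)^{2(\beta+\ep)/3},\]
which rearranges to
\[h_2(K)\ll_\ep H^{(1+12\ep)/(6-4\beta-4\ep)}.\]
The exponent tends to $\kappa$ as $\ep\to 0$, and Theorem \ref{Main} is
proved.

\end{document}
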